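\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bT}{\mathbb T}
\newcommand{\bR}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bw}{\mathbf w}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Vanishing viscosity limit over a periodic wall]
{Vanishing viscosity limit of the Navier-Stokes equations over an arbitrary periodic wall at rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

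\begin{abstract}
We study steady 2D Navier-Stokes flows sheared over a periodic no-slip wall of arbitrary shape. The flow is driven by a constant stress on a flat upper boundary, or by a prescribed shear at infinity. We prove that, as the viscosity tends to zero, every solution approaches a Couette flow $((y-d)_+,0)$ sliding on fluid at rest, where the plane $y=d$ lies at or above the crests of the wall. The convergence holds in $\dot H^1\cap L^\infty$, up to the wall, with an algebraic rate. No smallness of the wall and no a priori bound on the solutions are assumed. Thus the troughs fill with dead water, and a curved wall at rest does not select a flow of constant vorticity. We obtain the same classification for flows driven by a moving upper wall, provided they have a limit with no eddy attached to that wall. The height $d$ is read off from the mean velocity. We do not prove that it tends to the height of the crests.
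\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the steady Navier-Stokes system
\begin{equation}\label{ns}
\left\{
\begin{array}{l}
(u\p_x+v\p_y)u+\p_xp-\nu\Delta u=0,\\[3pt]
(u\p_x+v\p_y)v+\p_yp-\nu\Delta v=0,\\[3pt]
\p_xu+\p_yv=0
\end{array}
\right.
\end{equation}
in a horizontally periodic domain whose lower boundary is a curved wall at rest. Here $\bu=(u,v)$ is the velocity, $p$ is the pressure and $1/\nu$ is the Reynolds number.

Let $\bT=\bR/\mathbb Z$. The wall $\cS$ is any smooth simple closed curve that winds around the cylinder $\bT\times\bR$; it need not be a graph. Its highest points, the crests, are placed at $y=0$, and its lowest points at $y=-m$. For $0<R\le\infty$, let $\Om$ be the part of the cylinder above $\cS$ and below $y=R$. We impose the no-slip condition
\begin{equation}\label{noslip}
\bu=0\quad\text{on }\cS,
\end{equation}
and drive the flow by a unit shear:
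\begin{equation}\label{top}
\begin{array}{ll}
v=0,\quad \p_yu=1\quad\text{on }\{y=R\},&\text{if }R<\infty,\\[3pt]
v\text{ is bounded},\quad \p_yu-\p_xv\to1\text{ uniformly as }y\to\infty,\quad&\text{if }R=\infty.
\end{array}
\end{equation}
Solutions are smooth up to the boundary, and both $\bu$ and $p$ are periodic in $x$.

Formally, $\nu\to0$ gives the steady Euler equations with an impermeable boundary. These have infinitely many solutions. The Prandtl-Batchelor theory suggests that viscosity selects a flow of constant vorticity which fills $\Om$ and follows the wall. For a flat wall this is the Couette flow, and Fei, Pan and Zhao \cite{FPZ} constructed solutions converging to it when the flow is driven by a moving upper wall. We show that a curved wall selects something else. For $0\le d\le R$, $d<\infty$, set
\[
\bU_d(x,y)=\big((y-d)_+,\,0\big).
\]
This is a steady Euler flow with constant pressure. It consists of a Couette flow above the plane $y=d$ and dead water below it. To a solution of \eqref{ns}--\eqref{top} we attach the height of its effective no-slip plane,
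\begin{equation}\label{dstar}
d_*=\lim_{y\uparrow R}\Big(y-\int_\bT u(x,y)\,dx\Big).
\end{equation}

Our main result is the following.

\begin{theorem}\label{thmain}
Let $\cS$ be any wall as above and let $0<R\le\infty$. The problem \eqref{ns}--\eqref{top} has a solution for every $\nu>0$. There are constants $\nu_0,C>0$, depending only on $\cS$ and $\min\{R,1\}$, such that for $\nu\le\nu_0$ every solution has the following properties. The limit \eqref{dstar} exists,
\begin{equation}\label{dbound}
-C\nu^{1/50}\le d_*\le C\nu^{-1},
\end{equation}
and, with $d=\max\{d_*,0\}$,
\begin{equation}\label{mainest}
\|\na(\bu-\bU_d)\|_{L^2(\Om)}+\|\bu-\bU_d\|_{L^\infty(\Om)}\le C\nu^{1/101}.
\end{equation}
\end{theorem}

The second theorem imposes no condition on the tangential velocity at the upper boundary. It therefore covers the condition $\bu|_{y=R}=(\alpha+\delta f(x),0)$ of \cite{FPZ}, for any $\alpha$, $\delta$ and $f$.

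\begin{theorem}\label{thmoving}
Let $R<\infty$ and $\nu_n\to0$. Let $\bu_n$ solve \eqref{ns}--\eqref{noslip} with $\nu=\nu_n$ and $v_n=0$ on $\{y=R\}$, and suppose that $\bu_n\rightharpoonup\bu^0$ weakly in $L^4(\Om)$. Write $\bu^0=(\p_y\psi^0,-\p_x\psi^0)$ with $\psi^0|_\cS=0$, and assume that the flux $Q^0=\psi^0|_{y=R}$ satisfies
\begin{equation}\label{gyre}
Q^0>0,\qquad \psi^0<Q^0\quad\text{in }\Om.
\end{equation}
Then $\bu^0=A\bU_d$ for some $A>0$ and $0\le d<R$. Moreover, $\bu_n\to\bu^0$ strongly in $H^1(\Om\cap\{y<R'\})$ for every $R'<R$.
\end{theorem}

Condition \eqref{gyre} says that the limit has positive flux and no eddy attached to the upper wall. Nothing is assumed about its streamlines near $\cS$. The solutions of \cite{FPZ} satisfy the hypotheses, with $\cS$ flat and $d=0$.

\begin{remark}
Compared with \cite{FGLT1,FGLT2,FPZ,GXX,JT,PZZ}, the new features are these.
\begin{itemize}
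\item \textbf{All solutions, for all walls.} Theorem \ref{thmain} is not a perturbation result. It assumes no bound, no convergence and no boundary layer ansatz. Since \eqref{mainest} holds up to $\cS$, no solution has a Prandtl layer of order one.
\item \textbf{Complete separation.} The velocity tends to zero uniformly in the troughs. The flow above them is straight and does not see the shape of the wall. In particular, the effective no-slip plane is asymptotically never below the crests.
\item \textbf{Failure of the constant vorticity law.} Let $\cS$ be curved. A nonzero limit $\bU_d$ then has discontinuous vorticity. The attached flow, given by $\Delta\psi^0=A\ge0$ in $\Om$ and $Q^0>0$, satisfies \eqref{gyre} by the maximum principle. By Theorem \ref{thmoving}, it is not the limit of any sequence of solutions bounded in $L^4$. Thus the flatness of the lower wall in \cite{FPZ} is necessary.
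\end{itemize}
\end{remark}

\begin{remark}\label{remopen}
The theorems reduce the selection problem to the single number $d$, but they do not determine it. We expect that $d\to0$, and we have not proved this. In particular, we do not exclude that $d\to R$ along some sequence of solutions; in that case the local limit is zero. Theorem \ref{thmoving} does not assert that a sequence satisfying \eqref{gyre} exists over a curved wall. The exponents in Theorem \ref{thmain} have not been optimized.
\end{remark}

The constancy of the vorticity inside closed streamlines goes back to Prandtl \cite{Prandtl} and Batchelor \cite{Batchelor}. Its value in a disk was computed in \cite{Batchelor,Wood}, and periodic Prandtl layers on other curves were constructed in \cite{DIN}. Navier-Stokes solutions realizing this picture were obtained by Fei, Gao, Lin and Tao in a disk \cite{FGLT1} and in an annulus \cite{FGLT2}. A wall at rest was first treated in this setting in \cite{FPZ}. More recent results concern an expanding annulus \cite{PZZ}, counter-moving walls \cite{JT} and Navier friction \cite{CWW}. In these constructions the walls are straight or circular, and the solution is found near an asymptotic expansion.

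The closest classification result is due to Gui, Xie and Xu \cite{GXX}. They assume that the solutions converge in $L^\infty_{\rm loc}\cap H^1_{\rm loc}$ to an Euler flow of class $C^2(\overline\Om)$, and they prove that in a bounded domain this flow has constant vorticity. In Theorem \ref{thmain} the convergence is part of the conclusion, and the limit is in general only Lipschitz.

For attached layers, the steady Prandtl expansion has been justified in \cite{GN,GI,GM,IM}, among other works. Separation in the Prandtl equation itself is described in \cite{DM}. For rough walls, the wall laws of \cite{APV,JM,HP} are built on a Stokes corrector, so inertia is negligible at the scale of the roughness. The computations in \cite{NP,SHA} show eddies in the troughs, and \cite{NP} reports that inertia moves the effective no-slip plane towards the fluid. We know of no earlier rigorous description of this flow at large Reynolds number.

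We now outline the proof. Let $\psi$ be the stream function, with $\psi|_\cS=0$, and let $\om=\Delta\psi$.

\medskip
\noindent{\bf Uniform a priori estimates.}
A wall at rest does no work. Hence the enstrophy below a closed streamline $\Sigma$ winding around the cylinder equals $\int_\Sigma\om\,\p_n\psi$. If $\om\approx1$ above $\Sigma$, this bounds the solution below $\Sigma$. Conversely, a quantitative Prandtl-Batchelor lemma turns these bounds into $\om\approx1$ above a lower streamline. Starting from the top, we conclude that $\om$ is almost constant on each region separated from the wall by a flux much larger than $\nu^{1/4}$. That lemma rests on Amick's observation \cite{Amick} that $p+\frac12|\bu|^2-\om\psi$ is monotone along the level curves of $\om$. Localizing the vorticity energy identity by streamlines is also done, for the linearized problem, in \cite{JT}.

\medskip
\noindent{\bf Two estimates of the vertical momentum flux.}
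Let $P$ be the integral of $\om\,\p_y\psi$ over the region below a streamline of small flux. An eddy of constant vorticity contributes nothing to $P$, whatever its shape and speed, and so $P$ is small. On the other hand, an isoperimetric inequality bounds $P$ from below by the square of the circulation on that streamline, plus the excess length of the streamlines above it. So the streamline is slow and almost straight. Pairing an isoperimetric inequality with a Pohozaev identity is an idea of Lions \cite{Lions}, and the use of the Bernoulli function follows \cite{GW,Amick,KPR}.

\medskip
\noindent{\bf The moving upper wall.}
Here an exact identity bounds the enstrophy away from the upper wall by $\|\bu\|_{L^4}^4$. It comes from integrating twice across the streamlines, a device also used in \cite{GXX}. The two estimates above can then be carried out for the limit, where they become equalities.

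\medskip
Throughout, $\na^\perp=(\p_y,-\p_x)$, $\bar f(y)=\int_\bT f\,dx$ and $\tilde f=f-\bar f$. The area of a set $E$ is $|E|$, and $\osc_Ef=\sup_Ef-\inf_Ef$. The constant $C$ may change from line to line, and it never depends on the solution unless we say so.

Section \ref{sec2} contains the a priori estimates. In Section \ref{sec3} we prove the error estimates and existence, and so Theorem \ref{thmain}. Section \ref{sec4} treats the moving wall. The proof of the Prandtl-Batchelor lemma is postponed to Section \ref{sec5}, and the behavior at infinity to the Appendix.

\section{Uniform a priori estimates}\label{sec2}

In this section $\bu$ is any solution of \eqref{ns}--\eqref{top}. We fix $\bar\nu\ge1$ and assume $\nu\le\bar\nu$. All constants depend only on $m$ and $\bar\nu$.

No fluid crosses $\cS$, so $\bu=\na^\perp\psi$ for a periodic function $\psi$ with $\psi|_\cS=0$. Put
\[
\om=\Delta\psi=u_y-v_x,\qquad H=p+\tfrac12|\bu|^2 .
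\]
Let $Q=\psi|_{y=R}$ if $R<\infty$, and $Q=\infty$ if $R=\infty$. By \eqref{top}, $\om=1$ on the upper boundary, or in the limit $y\to\infty$. The system \eqref{ns} reads
\begin{equation}\label{bern}
\na H=\om\na\psi+\nu\na^\perp\om\quad\text{in }\Om,
\end{equation}
and it implies
\begin{equation}\label{transport}
\bu\cdot\na\om=\nu\Delta\om,\qquad \bu\cdot\na H=\nu\na\psi\cdot\na\om .
\end{equation}
We extend $\psi$, $\bu$ and $\om$ by zero below $\cS$. By \eqref{noslip}, the relation $\Delta\psi=\om$ still holds, and so $\bar u'=\bar\om$ on $(-\infty,R)$.

Averaging the first equation of \eqref{ns} in $x$ shows that $\nu\bar\om-\overline{uv}$ is constant for $0<y<R$. We evaluate it at the top, using Lemma \ref{leminf} if $R=\infty$. Since $\bar v=0$, this gives
\begin{equation}\label{stress}
\bar\om=1+\nu^{-1}\,\overline{\tilde u\,v},\qquad 0<y<R.
\end{equation}

For $t>0$, let $W_t$ be the connected component of $\{z\in\overline\Om:|\psi(z)|<t\}$ that contains $\cS$. It is bounded, and it increases with $t$. Call $t$ \emph{regular} if $\pm t$ are regular values of $\psi$ and $t\ne|Q|$. By Sard's theorem, almost every $t$ is regular.

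For regular $t$, the set $\Om\setminus\overline{W_t}$ has finitely many components. By the Jordan curve theorem, each of them is separated from $W_t$ by a single closed streamline on which $|\psi|=t$. At most one component reaches $y=R$, or infinity. We call it $U_t$, and we call its lower boundary $\Sigma_t$; this curve winds around the cylinder. If the upper boundary lies in $W_t$, we set $U_t=\emptyset$. The other components are topological discs, which we call \emph{eddies}. Define
\[
B_t=\Om\setminus\overline{U_t},\qquad \Gamma(t)=\int_{B_t}\om,\qquad Y_t=\max_{\overline{W_t}}y\in[0,R].
\]
Then $\Om\cap\{y>Y_t\}\subset U_t$. We have $Y_t=\max_{\Sigma_t}y$ if $U_t\neq\emptyset$, and $Y_t=R$ otherwise. Since $W_t$ is connected, every circle $\{y=c\}$ with $c\le Y_t$ contains a point where $|\psi|\le t$. Hence
\begin{equation}\label{line}
|\bar\psi(y)|\le t+\sup_x|\tilde\psi(x,y)|\le t+\|v(\cdot,y)\|_{L^2(\bT)},\qquad y\le Y_t.
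\end{equation}

The main estimate of this section is the following.

\begin{proposition}\label{propapriori}
There is a constant $C_0\ge1$ such that, for every regular $t\ge t_0:=C_0\nu^{1/4}$,
\begin{equation}\label{half}
|\om-1|\le\tfrac12\quad\text{in }U_t,
\end{equation}
and every component $D$ of $\Om\setminus\overline{W_t}$ satisfies
\begin{equation}\label{oscD}
\osc_D\om\le C\nu\big(t^{-4}+t^{-3/2}\big).
\end{equation}
If in addition $t\le1$, then
\begin{equation}\label{integrable}
\int_{U_t}|\om-1|\,(1+|\bu|)\le C\nu t^{-4}.
\end{equation}
\end{proposition}

The proof combines an energy estimate with the following form of the Prandtl-Batchelor theorem, which is proved in Section \ref{sec5}.

\begin{lemma}\label{lemPB}
Let $t>0$, $E=W_t\cap\{|\psi|>t/2\}$, and
\[
M=\int_E|\bu|^2|\om|,\qquad G=\int_E|\bu|^2 .
\]
Then every component $D$ of $\Om\setminus\overline{W_t}$ satisfies, with an absolute constant $C$,
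\begin{equation}\label{PB}
\osc_D\om\le C\Big(\frac{\nu M}{t^3}+\frac{\nu^2MG}{t^6}\Big).
\end{equation}
\end{lemma}

\subsection{Energy estimates}

\begin{lemma}\label{lemenergy}
Let $t$ be regular and suppose that \eqref{half} holds. Then
\begin{equation}\label{enstrophy}
\int_{B_t}\om^2\le\tfrac32\Gamma(t).
\end{equation}
The set $U_t$ is nonempty if and only if $t<Q$. In that case $\psi=t$ on $\Sigma_t$ and $\Gamma(t)=\int_{\Sigma_t}|\na\psi|$. Moreover,
\begin{gather}
\|\om\|^2_{L^2(y<Y_t)}+\|\tilde\psi\|^2_{H^2(y<Y_t)}\le C(1+t)^{1/2},\qquad Y_t\le C\nu^{-1}(1+t)^{1/2},\label{E1}\\
\|\bu\|_{L^4(y<Y_t)}\le C(1+t)^{5/8},\label{E2}\\
\int_{W_t}|\bu|^2|\om|\le C(1+t)^{3/2},\qquad \int_{W_t}|\bu|^2\le C\nu^{-1/2}(1+t)^{3/2}.\label{E3}
\end{gather}
\end{lemma}

\begin{proof}
{\bf The enstrophy.} Since $\bu$ is tangent to $\p B_t$, the integral of $\bu\cdot\na H$ over $B_t$ vanishes. By \eqref{transport} and \eqref{noslip},
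\begin{equation}\label{work}
\int_{B_t}\om^2=\int_{\p B_t\setminus\cS}\om\,\p_n\psi,\qquad \Gamma(t)=\int_{\p B_t\setminus\cS}\p_n\psi ,
\end{equation}
where $n$ is the outer normal. If $U_t=\emptyset$, the two integrals are equal, because $\om=1$ on $\{y=R\}$.

If $U_t\ne\emptyset$, then $\p_n\psi$ does not vanish on $\Sigma_t$, and $\frac12\le\om\le\frac32$ there. The first identity in \eqref{work} forces $\p_n\psi>0$. This gives \eqref{enstrophy} and the formula for $\Gamma(t)$. Since $|\psi|<t$ just below $\Sigma_t$, it also gives $\psi=t$ on $\Sigma_t$. The function $\psi$ is subharmonic in $U_t$ and exceeds $t$ just above $\Sigma_t$, so $Q>t$. Conversely, $Q>t$ clearly implies $U_t\neq\emptyset$.

Put $Y=Y_t$ and $V=\bar u(Y)=\int_{y<Y}\om$. Since $\om^2\le\frac32\om$ in $U_t$, \eqref{enstrophy} gives
\begin{equation}\label{V}
\int_{y<Y}\om^2\le\tfrac32V .
\end{equation}

{\bf The nonzero frequencies.} For $k\in2\pi\mathbb Z\setminus\{0\}$, the Fourier coefficient $\psi_k$ solves $\psi_k''-k^2\psi_k=\om_k$ on $(-\infty,R)$. It vanishes for $y<-m$ and at $y=R$. Let $\zeta$ be a positive weight with $|\zeta'|\le\zeta$. Testing the equation with $\zeta^2\psi_k$ gives
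\[
\|\zeta\psi_k'\|_2^2+k^2\|\zeta\psi_k\|_2^2\le\|\zeta\om_k\|_2\|\zeta\psi_k\|_2+2\|\zeta\psi_k\|_2\|\zeta\psi_k'\|_2 .
\]
Since $|k|\ge2\pi$, the last term can be absorbed, and therefore
\begin{equation}\label{weighted}
\int\zeta^2\big(\tilde\psi^2+|\na\tilde\psi|^2+|\na^2\tilde\psi|^2\big)\le C\int\zeta^2\om^2 .
\end{equation}
For $R=\infty$, there is no contribution from infinity when $\zeta$ is bounded, by Lemma \ref{leminf}. Take $\zeta=e^{-(y-Y)_+}$. By \eqref{V}, \eqref{half} and the Sobolev embedding,
\begin{equation}\label{tildepsi}
\|\tilde\psi\|_{H^2(y<Y)}+\|\tilde\psi\|_{L^\infty(y<Y)}+\|\na\tilde\psi\|_{L^4(y<Y)}\le C(1+V)^{1/2}.
\end{equation}

{\bf The zero frequency.} By \eqref{V} and the Cauchy inequality, $\bar u\ge V/2$ on $[Y-V/6,Y]$. Hence \eqref{line} and \eqref{tildepsi} give
\[
V^2/12\le\bar\psi(Y)-\bar\psi(Y-V/6)\le2t+C(1+V)^{1/2}.
\]
So $V\le C(1+t)^{1/2}$. This proves the first part of \eqref{E1}, and also $|\bar\psi|\le C(1+t)$ for $y\le Y$.

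Next we integrate \eqref{stress} over $(0,Y)$ and use $|\bar u(0)|\le(\frac32mV)^{1/2}$:
\[
Y\le V+|\bar u(0)|+\nu^{-1}\int_{y<Y}|\na\tilde\psi|^2\le C\nu^{-1}(1+t)^{1/2}.
\]
Finally, an integration by parts gives
\[
\int_{-\infty}^Y\bar u^4=\bar\psi(Y)V^3-3\int_{-\infty}^Y\bar\psi\,\bar u^2\,\bar\om
\le C(1+t)^{5/2}+C(1+t)^{5/4}\Big(\int_{-\infty}^Y\bar u^4\Big)^{1/2}.
\]
Together with \eqref{tildepsi}, this proves \eqref{E2}. Since $W_t\subset\{-m\le y\le Y\}$, \eqref{E3} follows from \eqref{E1}, \eqref{E2} and H\"older's inequality.
\end{proof}

\subsection{Constancy of the vorticity}

\begin{proof}[Proof of Proposition \ref{propapriori}]
Property \eqref{half} holds for large $t$: either $U_t$ is empty, or we use $\om\to1$ and Lemma \ref{leminf}. If it holds for one regular value, it holds for all larger ones. Let $t_*$ be the infimum of the regular values for which it holds.

Suppose $t_*>\nu^{1/4}$, and choose regular values $t'\in(t_*/2,t_*)$ and $t\in(t_*,2t_*)$. Then \eqref{half} fails at $t'$. Since $1$ lies in the closure of $\om(U_{t'})$, we have $\osc_{U_{t'}}\om>\frac12$. Apply Lemma \ref{lemPB} at $t'$, and bound $M$ and $G$ by \eqref{E3} at $t$. This gives
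\[
\frac12<C\Big(\frac{\nu(1+t_*)^{3/2}}{t_*^3}+\frac{\nu^{3/2}(1+t_*)^3}{t_*^6}\Big)\le C\nu\big(t_*^{-4}+t_*^{-3/2}\big).
\]
Hence $t_*\le C\nu^{1/4}$ in all cases, which proves \eqref{half}. The same computation, now at a regular $t\ge t_0$, proves \eqref{oscD}. In particular,
\begin{equation}\label{decay}
\sup_{U_t}|\om-1|\le C\nu\big(t^{-4}+t^{-3/2}\big).
\end{equation}

To prove \eqref{integrable}, let $s_0=t$ and choose regular $s_k\in[2^kt,2^{k+1}t)$ for $k\ge1$. The sets $A_k=U_{s_k}\setminus U_{s_{k+1}}$ cover $U_t$. We have $A_k\subset\{y\le Y_{s_{k+1}}\}$ and $\om\ge\frac12$ on $A_k$, so \eqref{E1} gives $|A_k|\le C(1+s_k)^{1/2}$. By \eqref{E2}, $\int_{A_k}(1+|\bu|)\le C(1+s_k)$. Therefore the left side of \eqref{integrable} is at most
\[
C\nu\sum_{k\ge0}\big(s_k^{-4}+s_k^{-3/2}\big)(1+s_k)\le C\nu t^{-4}.\qedhere
\]
\end{proof}

\section{$\dot H^1$ and $L^\infty$ error estimates and existence}\label{sec3}

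Until Section \ref{subsexist} we take $\bar\nu=1$, and we let $\nu$ be so small that $t_0\le\nu^{1/5}$ and $4\nu^{1/25}\le1$. The key step is to find a streamline that is both slow and almost straight.

\begin{proposition}\label{propflat}
There is a regular $r\in[\nu^{1/5},4\nu^{1/25}]$ such that
\begin{equation}\label{flat}
\Gamma(r)+\big|U_r\cap\{y<Y_r\}\big|\le C\nu^{1/50}.
\end{equation}
\end{proposition}

We prove it by estimating
\[
P(t)=\int_{B_t}\om\,\psi_y
\]
from above and from below. Note that
\begin{equation}\label{divF}
\om\psi_y=\operatorname{div}\mathbf F,\qquad \mathbf F=\big(-uv,\ \tfrac12(u^2-v^2)\big),
\end{equation}
and that $\mathbf F=0$ on and below $\cS$. In particular,
\begin{equation}\label{lid}
\Gamma(t)=\bar u(R),\qquad P(t)=\tfrac12\overline{u^2}(R)\ge\tfrac12\Gamma(t)^2\qquad\text{if }U_t=\emptyset .
\end{equation}

\subsection{Upper bound for the momentum flux}

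\begin{lemma}\label{lemupper}
If $t\in[\nu^{1/5},2\nu^{1/5}]$ is regular, then $|P(t)|\le C\nu^{2/25}$.
\end{lemma}

\begin{proof}
The region $B_t$ may be very deep, so we use a cutoff. Let $Y=Y_t$, and set
\[
\Lambda=t^{-2/5},\qquad Z=\bT\times(Y-\Lambda,Y),\qquad \chi(y)=\Lambda^{-1}(y-Y+\Lambda)_+\quad(y\le Y).
\]
Since $t^2\Lambda\le1$, \eqref{line} and \eqref{E1} bound both $\psi$ and $\na^2\psi$ in $L^2(Z)$. As $\Lambda\ge1$, it follows that
\begin{equation}\label{slab}
\|\psi\|_{H^2(Z)}\le C.
\end{equation}

Up to a null set, $\Om\cap\{y<Y\}$ is the disjoint union of $W_t$, the eddies $D_j$, and $T=U_t\cap\{y<Y\}$. By \eqref{divF},
\[
\int_{y<Y}(1-\chi)\om\psi_y=\frac12\int_Z\chi'(u^2-v^2).
\]
Consequently,
\[
P(t)=\underbrace{\frac12\int_Z\chi'(u^2-v^2)}_{I_1}+\underbrace{\int_{W_t}\chi\om\psi_y}_{I_2}
+\underbrace{\sum_j\int_{D_j}\chi\om\psi_y}_{I_3}-\underbrace{\int_T(1-\chi)\om\psi_y}_{I_4}.
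\]

\noindent{\bf Term $I_1$}: By \eqref{slab}, $|I_1|\le C\Lambda^{-1}$.

\smallskip
\noindent{\bf Term $I_2$}: Let $\beta=\max\{-t,\min\{\psi,t\}\}$. By \eqref{slab} and the trace theorem,
\[
\int_{W_t}\chi^2|\na\psi|^2\le\int_Z\chi^2\na\beta\cdot\na\psi
=\int_{y=Y}\beta u-\int_Z\beta\big(\chi^2\om+2\chi\chi'u\big)\le Ct\Lambda^{1/2}.
\]
Hence $|I_2|\le Ct^{1/2}\Lambda^{1/4}$.

\smallskip
\noindent{\bf Term $I_3$}: Let $\om_j$ be the point of $\om(\overline{D_j})$ closest to $0$, and let $\psi_j=\pm t$ be the value of $\psi$ on $\p D_j$. On $D_j$ we have $|\om_j|\le|\om|$, and $|\om-\om_j|\le C\nu t^{-4}$ by \eqref{oscD}. Moreover,
\[
\int_{D_j}\chi\psi_y=-\int_{D_j}\chi'(\psi-\psi_j).
\]
Therefore
\[
|I_3|\le\Lambda^{-1}\int_Z|\om|(|\psi|+t)+C\nu t^{-4}\int_Z|u|\le C\Lambda^{-1}+C\nu t^{-4}\Lambda^{1/2}.
\]

\noindent{\bf Term $I_4$}: The function $(1-\chi)(\psi-t)$ vanishes on $\p T$, so
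\[
\int_T(1-\chi)\psi_y=\int_T\chi'(\psi-t).
\]
Since $1\le2\om$ on $T$, this is at most $C\Lambda^{-1}$ in absolute value, as for $I_3$. By \eqref{integrable}, $|I_4|\le C\Lambda^{-1}+C\nu t^{-4}$.

\smallskip
Adding the four bounds, we get $|P(t)|\le C(t^{2/5}+\nu t^{-21/5})\le C\nu^{2/25}$.
\end{proof}

\subsection{Lower bound for the momentum flux}

For regular $r\in[t_0,Q)$, let $\ell(r)\ge1$ be the length of $\Sigma_r$.

\begin{lemma}\label{lemlower}
Let $t\in[t_0,1]$ be regular, with $t<Q$. For every regular $r>t$,
\begin{equation}\label{Pgrowth}
\big|P(r)-P(t)-(\min\{r,Q\}-t)\big|\le C\nu t^{-4}.
\end{equation}
Moreover,
\begin{equation}\label{iso}
\frac12\Gamma(t)^2+\frac12\int_t^Q\big(\ell(s)^2-1\big)\,ds\le P(t)+C\nu t^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
The curves $\Sigma_t$ and $\Sigma_r$ wind once around the cylinder. By the divergence theorem,
\[
\int_{U_t\setminus U_r}\psi_y=\min\{r,Q\}-t.
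\]
So \eqref{Pgrowth} follows from \eqref{integrable}.

Let $e(s)=\sup_{U_s}|\om-1|\le\frac12$. By \eqref{decay}, $\int_t^Qe\,ds\le C\nu t^{-3}$. The function $\Gamma$ is nondecreasing on the regular values $s\ge t$, because $\om>0$ in $U_t$. For regular $s<Q$, the coarea formula and the Cauchy inequality give
\[
\Gamma(s)\Gamma'(s)=\int_{\Sigma_s}|\na\psi|\int_{\Sigma_s}\frac{\om}{|\na\psi|}\ge(1-e(s))\,\ell(s)^2
\ge1-e(s)+\tfrac12\big(\ell(s)^2-1\big).
\]
We integrate this from $t$ to a regular $r<Q$; any jumps of $\Gamma$ have the favorable sign. Subtracting \eqref{Pgrowth}, we obtain
\[
\tfrac12\Gamma(r)^2-P(r)\ge\tfrac12\Gamma(t)^2-P(t)+\frac12\int_t^r(\ell^2-1)\,ds-C\nu t^{-4}.
\]
It remains to show that the upper limit of the left side, as $r\uparrow Q$, is at most $C\nu t^{-4}$. For $R=\infty$, this is Lemma \ref{leminf}(ii). For $R<\infty$, take a regular $r'>Q$. Then $\Gamma(r)\le\Gamma(r')$, and $P(r)\ge P(r')-(Q-r)-C\nu t^{-4}$ by \eqref{Pgrowth}. The claim now follows from \eqref{lid}.
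\end{proof}

\begin{proof}[Proof of Proposition \ref{propflat}]
Fix a regular $t\in[\nu^{1/5},2\nu^{1/5}]$ and let $\tau=\nu^{1/25}$. By Lemma \ref{lemupper}, $|P(t)|+\nu t^{-4}\le C\tau^2$.

Suppose first that $Q\le t+\tau$. Take a regular $r\in(t+\tau,t+2\tau)$; then $U_r=\emptyset$. If $U_t=\emptyset$, then $P(r)=P(t)$, and otherwise \eqref{Pgrowth} applies. In both cases $P(r)\le C\tau$, and \eqref{lid} gives \eqref{flat}.

Suppose now that $Q>t+\tau$. By \eqref{iso}, there is a regular $r\in(t,t+\tau)$ with $\ell(r)^2-1\le C\tau$. By \eqref{Pgrowth}, $P(r)\le C\tau$. So \eqref{iso}, applied at $r$, gives $\Gamma(r)\le C\tau^{1/2}$. Let $h=\osc_{\Sigma_r}y$. Along $\Sigma_r$, the total variation of $x$ is at least $1$ and that of $y$ is at least $2h$. Hence $\ell(r)^2\ge1+4h^2$, and $h\le C\tau^{1/2}$. Since $U_r\cap\{y<Y_r\}$ lies in a slab of height $h$, \eqref{flat} follows.
\end{proof}

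\subsection{The error estimates}

\begin{proposition}\label{properror}
For small $\nu$, every solution satisfies \eqref{dbound} and \eqref{mainest}.
\end{proposition}

\begin{proof}
Let $r$ be given by Proposition \ref{propflat}, and put
\[
d_0=Y_r,\qquad \phi=\psi-\tfrac12(y-d_0)_+^2,\qquad \bw=\na^\perp\phi=\bu-\bU_{d_0}.
\]
By \eqref{E1}, $0\le d_0\le C\nu^{-1}$.

{\bf The $\dot H^1$ estimate.} The function $\Delta\phi$ equals $\om$ on $B_r$ and on $U_r\cap\{y<d_0\}$, and it equals $\om-1$ on $\{y>d_0\}\subset U_r$. Thus \eqref{enstrophy}, \eqref{half}, \eqref{integrable} and \eqref{flat} give
\begin{equation}\label{Lapphi}
\int|\Delta\phi|^2\le C\nu^{1/50},\qquad \sup_{y\ge d_0}\big|\bar u(y)-(y-d_0)\big|\le C\nu^{1/50}.
\end{equation}
For the second bound we used that $\bar u(y)-(y-d_0)$ is the integral of $\Delta\phi$ below the height $y$. The limit \eqref{dstar} exists by \eqref{integrable}, and $|d_*-d_0|\le C\nu^{1/50}$. This proves \eqref{dbound}.

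We have $\tilde\phi=\tilde\psi$ and $\bar\phi''=\overline{\Delta\phi}$. So \eqref{weighted}, with $\zeta=1$ and with $\Delta\phi$ in place of $\om$, gives
\begin{equation}\label{H1}
\|\tilde\psi\|_{H^2}+\|\na\bw\|_{L^2}\le C\nu^{1/100}.
\end{equation}

{\bf The $L^\infty$ estimate.} For $y\le d_0$, \eqref{line} and \eqref{H1} give $|\bar\psi|\le C\nu^{1/100}$. Interpolating with \eqref{Lapphi} on unit intervals, we find $|\bar u|\le C\nu^{1/100}$ there. Hence
\[
\|\bw\|_{H^1(Z)}\le C\nu^{1/100}
\]
for every slab $Z$ of unit height.

If $Z\subset\{y<d_0+4\}$, it follows that $\|\bu\cdot\na\bu\|_{L^{4/3}(Z)}\le C$. We apply the local $W^{2,q}$ estimates for the Stokes system, in the interior and up to the boundary \cite[Chapter IV]{Galdi}; near $y=R$ we first reflect $(u-(y-R),v)$. With the embedding $W^{2,4/3}\subset C^{1/2}$, they give $\|\bw\|_{C^{1/2}}\le C\nu^{-1}$ on $\{y<d_0+3\}$. On $\{y>d_0\}$ we have $|\Delta\phi|\le\frac12$. So $\|\bw\|_{C^{1/2}}\le C$ on $\{y>d_0+1\}$, by the corresponding estimates for the Laplacian.

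For any $2\le q<\infty$ and any unit slab $Z$, we therefore have
\[
\|\bw\|_{L^\infty(Z)}\le C_q\|\bw\|_{L^q(Z)}^{\frac q{q+4}}\|\bw\|_{C^{1/2}(Z)}^{\frac4{q+4}}\le C_q\,\nu^{\frac{q/100-4}{q+4}} .
\]
For large $q$, the exponent exceeds $1/101$.

Finally, $|d-d_0|\le|d_*-d_0|\le C\nu^{1/50}$. Replacing $\bU_{d_0}$ by $\bU_d$ changes the left side of \eqref{mainest} by at most $|d-d_0|^{1/2}+|d-d_0|$. This proves \eqref{mainest}.
\end{proof}

\subsection{Existence}\label{subsexist}

\begin{proposition}\label{propexist}
The problem \eqref{ns}--\eqref{top} has a solution for every $\nu>0$ and $0<R\le\infty$.
\end{proposition}

\begin{proof}
Let $R<\infty$. Let $X$ be the space of divergence-free fields in $H^1(\Om)$ that vanish on $\cS$ and are horizontal on $\{y=R\}$. We look for $\bu\in X$ with
\[
\nu\int_\Om\na\bu:\na\boldsymbol\varphi+\int_\Om(\bu\cdot\na\bu)\cdot\boldsymbol\varphi=\nu\int_{y=R}\varphi_1\qquad\text{for all }\boldsymbol\varphi\in X.
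\]
The nonlinear term vanishes for $\boldsymbol\varphi=\bu$, so the Galerkin method gives a solution. De Rham's theorem in $\Om$ gives a periodic pressure, and the solution is smooth by elliptic regularity.

Now fix $\nu$, let $R\to\infty$, and allow the constants to depend on $\nu$ but not on $R$. Apply Proposition \ref{propapriori} and Lemma \ref{lemenergy} with $\bar\nu=\max\{\nu,1\}$ and a regular $t\in(t_0,t_0+1)$. Then $Y_t\le C$, $\om$ is bounded in $L^2(y<Y_t)$, and $|\om|\le\frac32$ for $y>Y_t$.

By \eqref{weighted} with $\zeta=e^{-|y-c|}$, $\tilde\psi$ is bounded in $H^2$ on all unit slabs. So $\bu$ is locally bounded in $H^1$, and interior estimates bound $v$ on $\{Y_t+1<y<R-1\}$. Furthermore, \eqref{decay} and the bound $Y_s\le C(1+s)^{1/2}$ give $|\om-1|\le Cy^{-3}$ for large $y$. By elliptic regularity, a subsequence converges in $C^\infty_{\rm loc}$, up to $\cS$, to a solution with $R=\infty$.
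\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Combine Propositions \ref{properror} and \ref{propexist}.
\end{proof}

\section{The strip with a moving upper wall}\label{sec4}

In this section $R<\infty$, and \eqref{top} is replaced by the single condition $v|_{y=R}=0$. The identities \eqref{bern}, \eqref{transport} and \eqref{divF} remain valid. Since the vorticity is unknown on the upper wall, we need a version of Lemma \ref{lemPB} that stays away from both walls. It is also proved in Section \ref{sec5}.

\begin{lemma}\label{lemPB2}
Assume $Q>0$ and $0<t\le Q/4$. Put $\rho=\min\{|\psi|,|\psi-Q|\}$, and let $\cW_t$ be the union of the two components of $\{z\in\overline\Om:\rho(z)<t\}$ that contain the walls. Then \eqref{PB} holds for every component $D$ of $\Om\setminus\overline{\cW_t}$, with $M$ and $G$ defined using $E=\cW_t\cap\{\rho>t/2\}$.
\end{lemma}

The next identity replaces Lemma \ref{lemenergy}.

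\begin{lemma}\label{lemquartic}
If $\Phi\in C^2(\bR)$ vanishes near $Q$, then
\begin{gather}
\int_\Om\Phi(\psi)\om^2=-\int_\Om\Phi'(\psi)\,\om\,|\bu|^2,\label{Q1}\\
\int_\Om\Phi(\psi)\big(\om^2+2|\na^2\psi|^2\big)=\int_\Om\Phi''(\psi)|\bu|^4.\label{Q2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{transport},
\[
\nu\int\Phi(\psi)\na\psi\cdot\na\om=\int\Phi(\psi)\,\bu\cdot\na H=0.
\]
We integrate the left side by parts in two ways. There are no boundary terms, because $\na\psi=0$ on $\cS$ and $\Phi(\psi)=0$ near $\{y=R\}$. One way gives \eqref{Q1}. The other gives
\[
\int\Phi(\psi)|\na^2\psi|^2=-\int\Phi'(\psi)\,\na^2\psi(\na\psi,\na\psi).
\]
Identity \eqref{Q2} now follows from
\[
\int\Phi''(\psi)|\na\psi|^4=-\int\Phi'(\psi)\Big(\om|\na\psi|^2+2\,\na^2\psi(\na\psi,\na\psi)\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmoving}]
By Morrey's embedding, $\psi_n\to\psi^0$ uniformly, and so $Q_n\to Q^0$. For small $\sigma>0$, fix a smooth function $0\le\Phi_\sigma\le1$ that equals $1$ on $(-\infty,Q^0-2\sigma]$ and $0$ on $[Q^0-\sigma,\infty)$. By \eqref{Q2}, for large $n$,
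\begin{equation}\label{H2bound}
\int_{\{\psi_n\le Q^0-2\sigma\}}|\na^2\psi_n|^2\le C_\sigma .
\end{equation}
By \eqref{gyre}, $\psi_n$ is then bounded in $H^2(y<R')$ for each $R'<R$. Hence $\psi^0$, extended by zero below $\cS$, belongs to $H^2(y<R')$.

{\bf The limiting vorticity is piecewise constant.} Let $O$ be a component of $\{z\in\Om:\psi^0(z)\ne0\}$, and let $K\subset O$ be compact and connected, with nonempty interior. By \eqref{gyre}, we can fix $t>0$ so that, for large $n$, $K$ lies in a single component of $\Om\setminus\overline{\cW_t}$ for $\psi_n$.

For large $n$, the set $E$ of Lemma \ref{lemPB2} lies in $\{\psi_n\le Q^0-t/4\}$. So $M$ and $G$ are bounded, by \eqref{H2bound} and the $L^4$ bound, and $\osc_K\om_n\to0$. It follows that $\om^0=\Delta\psi^0$ is constant on $O$, and that $\om_n\to\om^0$ locally uniformly in $O$.

Let $U$ be the component adjacent to $\{y=R\}$, and let $A$ be the value of $\om^0$ on $U$. Since $\psi^0$ is constant on $\{y=R\}$, it is smooth up to this line. Thus $\psi^0\in H^2(\Om)$.

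{\bf The flow in $U$ is a Couette flow.} We have $\int_U\psi^0_y=Q^0$, and $\int_O\psi^0_y=0$ for every other component $O$. Also $\na\psi^0=0$ almost everywhere on $\{\psi^0=0\}$. By \eqref{divF},
\begin{equation}\label{limP}
\frac12\int_\bT u^0(x,R)^2\,dx=\int_\Om\om^0\psi^0_y=AQ^0 .
\end{equation}
If $A=0$, then $\psi^0-Q^0$ is harmonic in $U$ with zero Cauchy data on $\{y=R\}$. It would vanish in $U$, contrary to \eqref{gyre}. So $A>0$.

For almost every $r\in(0,Q^0)$, the set $U\cap\{\psi^0=r\}$ is a finite union of smooth closed curves. It meets every vertical line, so its length is at least $1$. Its circulation is
\[
\Gamma^0(r)=\int_{U\cap\{\psi^0=r\}}|\na\psi^0|=\overline{u^0}(R)-A\,\big|U\cap\{\psi^0>r\}\big| .
\]
This is positive and nondecreasing in $r$. As in Lemma \ref{lemlower}, $\Gamma^0\,(\Gamma^0)'\ge A$ almost everywhere. Integration gives $\overline{u^0}(R)\ge(2AQ^0)^{1/2}$.

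Comparing with \eqref{limP}, we have equality in the Cauchy inequality, so $u^0\equiv(2AQ^0)^{1/2}$ on $\{y=R\}$. Let $d=R-(2Q^0/A)^{1/2}$. Then $\psi^0-\frac A2(y-d)^2$ is harmonic in $U$ with zero Cauchy data on $\{y=R\}$, and so it vanishes in $U$. Since $\psi^0\neq0$ in $U$ and $\psi^0=0$ on $\p U\setminus\{y=R\}$, we get $U=\{d<y<R\}$. As $U\subset\Om$, we have $d\ge0$.

{\bf The fluid below $U$ is at rest.} Take $\sigma$ so small that $\psi^0<Q^0-3\sigma$ outside $U$. For large $n$, $\Phi_\sigma'(\psi_n)$ is supported in a fixed compact subset of $U$. There $\om_n\to A$ uniformly and $\bu_n\to\bu^0$ in $L^2$. By \eqref{Q1},
\[
\lim_{n\to\infty}\int_\Om\Phi_\sigma(\psi_n)\om_n^2=-A\int_U\Phi_\sigma'(\psi^0)|\psi^0_y|^2=A^2\int_U\Phi_\sigma(\psi^0).
\]
By weak lower semicontinuity, the left side is at least
\[
A^2\int_U\Phi_\sigma(\psi^0)+\int_{\Om\setminus U}(\om^0)^2.
\]
So $\om^0=0$ outside $U$. Thus $\psi^0$ is harmonic in $\{y<d\}$ and vanishes below $\cS$, and hence it vanishes in $\{y<d\}$. This shows $\bu^0=A\bU_d$.

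The norms converge as well, so $\Phi_\sigma(\psi_n)^{1/2}\om_n$ converges strongly in $L^2$. Since $\sigma$ is arbitrarily small, $\om_n\to\om^0$ in $L^2(y<R')$ for every $R'<R$. Interior elliptic estimates for the extended functions $\psi_n-\psi^0$ then give the strong $H^1$ convergence of $\bu_n$.
\end{proof}

\section{Proof of the Prandtl-Batchelor lemmas}\label{sec5}

We prove Lemmas \ref{lemPB} and \ref{lemPB2} together. In the case of Lemma \ref{lemPB}, write $\rho=|\psi|$ and $\cW_r=W_r$. For $t/2\le r\le t$, let $D_r$ be the component of $\Om\setminus\overline{\cW_r}$ containing $D$, and set
\[
a(r)=\osc_{D_r}\om,\qquad N(r)=\int_{D_r}|\na\om|^2,\qquad L_r=\p D_r\cap\Om .
\]
The functions $a$ and $N$ are nonincreasing, and $a$ is finite.

Call $r$ regular if $\{\rho=r\}$ meets neither $\p\Om$ nor the critical set of $\psi$. Almost every $r$ is regular. For regular $r\in(t/2,t)$, the set $L_r$ lies in $E\cap\{\rho=r\}$. It consists of at most two closed streamlines, one for each component of $\cW_r$. By the coarea formula,
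\begin{equation}\label{coarea}
\int_{t/2}^t\int_{L_r}g\,d\ell\,dr\le\int_Eg\,|\na\psi|\qquad\text{for all }g\ge0 .
\end{equation}
Fix $t/2<r_0<r_3\le t$ and put $h=(r_3-r_0)/4$.

\subsection{Estimate of the vorticity gradient}

Let $c$ be the point of the closure of $\om(D_{r_0})$ closest to $0$. Then $(\om-c)^2\le a(r_0)|\om|$ on $\overline{D_{r_0}}$. For regular $r>r_0$, we multiply the first equation in \eqref{transport} by $\om-c$ and integrate over $D_r$. Since $\bu$ is tangent to $\p D_r$,
\begin{equation}\label{Nflux}
N(r)=\int_{L_r}(\om-c)\,\p_n\om .
\end{equation}
In Lemma \ref{lemPB}, $D_r$ may reach the top, but there is no contribution from there. If $R<\infty$, then $\om=1$ on $\{y=R\}$, and $\nu\int\om_y\,dx=\int H_x\,dx=0$ on this line by \eqref{bern}. If $R=\infty$, we use Lemma \ref{leminf}(iii), which also shows that $N(r)$ is finite.

Let $\mu(r)=\int_{L_r}(\om-c)^2|\na\psi|$. By \eqref{Nflux} and the Cauchy inequality, for almost every $r$,
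\[
N(r)^2\le\mu(r)\int_{L_r}\frac{|\na\om|^2}{|\na\psi|}\le-\mu(r)N'(r).
\]
If $N(r_0+h)>0$, then $1/N$ is nondecreasing on $(r_0,r_0+h]$, with derivative at least $1/\mu$. Hence
\[
\frac1{N(r_0+h)}\ge\int_{r_0}^{r_0+h}\frac{dr}{\mu(r)}\ge h^2\Big(\int_{r_0}^{r_0+h}\mu\,dr\Big)^{-1}.
\]
By \eqref{coarea}, we conclude in all cases that
\begin{equation}\label{Nbound}
N_1:=N(r_0+h)\le h^{-2}a(r_0)\,M .
\end{equation}

\subsection{Estimate of the oscillation}

By \eqref{coarea} and the Cauchy inequality, there are regular values
\[
r_1\in(r_0+h,r_0+2h),\qquad r_2\in(r_0+3h,r_3)
\]
with $\int_{L_{r_i}}|\na\om|\le h^{-1}(N_1G)^{1/2}$ for $i=1,2$. By \eqref{bern}, the derivative of $H$ along a streamline is at most $\nu|\na\om|$ in absolute value. So each curve $\Sigma$ in $L_{r_1}\cup L_{r_2}$ has a constant $H_\Sigma$ with
\begin{equation}\label{oscH}
|H-H_\Sigma|\le\nu h^{-1}(N_1G)^{1/2}\quad\text{on }\Sigma.
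\end{equation}

Let $\psi_\Sigma$ be the value of $\psi$ on $\Sigma$. If $\Sigma\subset L_{r_1}$ and $\Sigma'\subset L_{r_2}$, then $|\psi_\Sigma-\psi_{\Sigma'}|\ge h$; in Lemma \ref{lemPB2} this uses $t\le Q/4$. Let $\mathcal A$ be the set of the quotients
\[
\frac{H_\Sigma-H_{\Sigma'}}{\psi_\Sigma-\psi_{\Sigma'}}
\]
over all such pairs. It has at most four elements.

Let $\lambda\ne1$ be a regular value of $\om$ in the interval $\om(D_{r_3})$. Follow the level curve $\{\om=\lambda\}$ from a point of $D_{r_3}$, in the direction of $\na^\perp\om$. By \eqref{bern}, along this curve
\begin{equation}\label{amick}
\frac{d}{d\ell}(H-\lambda\psi)=\nu|\na\om|>0 .
\end{equation}
Since $H$ and $\psi$ are single valued, the curve is not closed, and so it leaves every compact subset of $\Om$. On the other hand, $\{\om=\lambda\}\cap\overline{D_{r_1}}$ is a compact subset of $\Om$; in Lemma \ref{lemPB} this uses $\lambda\neq1$.

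Therefore the curve contains an arc in $\overline{D_{r_1}}$ that joins a curve of $L_{r_2}$ to a curve of $L_{r_1}$. We integrate \eqref{amick} along this arc and use \eqref{oscH}:
\[
\dist(\lambda,\mathcal A)\le2\nu h^{-2}(N_1G)^{1/2}+\nu h^{-1}\int_{\{\om=\lambda\}\cap D_{r_1}}|\na\om| .
\]
Now integrate in $\lambda$ over $\om(D_{r_3})$, an interval of length $a(r_3)$. The integral of the left side is at least $a(r_3)^2/16$. With the coarea formula for $\om$, we obtain
\[
\tfrac1{16}a(r_3)^2\le2\nu h^{-2}(N_1G)^{1/2}a(r_3)+\nu h^{-1}N_1 .
\]
By Young's inequality and \eqref{Nbound},
\begin{equation}\label{iter}
a(r_3)^2\le C\,a(r_0)\,h^{-6}\big(\nu Mt^3+\nu^2MG\big).
\end{equation}

Finally, let
\[
a^*=\sup_{t/2<r\le t}(r-t/2)^6a(r)<\infty.
\]
For $t/2<r\le t$, apply \eqref{iter} with $r_3=r$ and with $r_0$ the midpoint of $t/2$ and $r$. Taking the supremum over $r$ gives
\[
(a^*)^2\le Ca^*\big(\nu Mt^3+\nu^2MG\big).
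\]
Since $\osc_D\om=a(t)\le(t/2)^{-6}a^*$, this proves \eqref{PB}. \qed

\section{Appendix}

Here we prove the facts about the case $R=\infty$ that were used above. The constants in this section may depend on the solution.

\begin{lemma}\label{leminf}
Let $\bu$ solve \eqref{ns}--\eqref{top} with $R=\infty$.
\begin{itemize}
\item[(i)] As $y\to\infty$, we have $\tilde\psi\to0$, $\na\tilde\psi\to0$ and $u/y\to1$, uniformly in $x$. Every large $r$ is regular, $\Sigma_r$ is a graph on which $y\sim\sqrt{2r}$, and $\Gamma(r)\le C\sqrt r$.
\item[(ii)] $\limsup_{r\to\infty}\big(\frac12\Gamma(r)^2-P(r)\big)\le0$.
\item[(iii)] For every constant $c$, $\int_{\Sigma_r}(\om-c)\p_n\om\to0$ as $r\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $\tilde\psi_x=-v$ is bounded, so is $\tilde\psi$. Moreover, $\Delta\tilde\psi=\tilde\om\to0$. By interior estimates, any sequence of translates $\tilde\psi(x,y+y_n)$ with $y_n\to\infty$ has a subsequence converging in $C^1_{\rm loc}$. The limit is a bounded harmonic function on the cylinder with zero mean, so it is zero. Since $\bar u'=\bar\om\to1$, we get $u\sim y$ and $\psi\sim y^2/2$. The remaining statements follow.

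(ii) Let $\Sigma_r=\{y=f(x)\}$, so that $f'=v/u$. By \eqref{divF}, and with $\bu$ evaluated on $\Sigma_r$,
\[
P(r)=\frac12\int_\bT|\bu|^2\,dx,\qquad \Gamma(r)=\int_\bT|\bu|\sqrt{1+f'^2}\,dx .
\]
By the Cauchy inequality and (i),
\[
\tfrac12\Gamma(r)^2-P(r)\le P(r)\sup_{\Sigma_r}\frac{v^2}{u^2}\le C\sup_{\Sigma_r}v^2\to0.
\]

(iii) Let $n$ be the upward normal and $I(r)=\int_{\Sigma_r}(\om-c)\p_n\om$. By \eqref{transport} and the Cauchy inequality, for large $r$,
\[
I'(r)=\int_{\Sigma_r}\frac{|\na\om|^2}{|\na\psi|},\qquad I(r)^2\le C\,\Gamma(r)\,I'(r)\le C\sqrt r\,I'(r).
\]
Note that $\int^\infty r^{-1/2}dr=\infty$. If $I$ were positive at some large $r$, it would blow up at a finite value of $r$. So $I$ is nonpositive and nondecreasing. If its limit were negative, the same inequality would give $I\to+\infty$. Hence $I\to0$.
\end{proof}

\end{document}
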